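\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ida}{\mathfrak{a}}
\newcommand{\idb}{\mathfrak{b}}
\newcommand{\qed}{\hspace*{\fill}$\Box$\par\medskip}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}{Lemma}[section]

\begin{document}

\title{The Number of isolated Singularities\\ on Sextic and Septic Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A sextic surface in $\PP_3(\C)$ has at most 65 isolated singular points,
whatever their types, and if it has 65, they are all nodes. In each degree
$\leq 7$ the maximal number of isolated singularities equals the maximal
number of nodes.
\end{abstract}

\setcounter{section}{-1}

\section{Introduction}

Let $Y \subset \PP_3(\C)$ be a surface of degree $d$. A singular point of
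$Y$ has {\em type} $A_k$ if in suitable analytic coordinates $Y$ is given
there by
$$x^2+y^2+z^{k+1}=0.$$
Points of type $A_1$ are {\em nodes}, and points of type $A_2$ are
{\em cusps}. The surface is {\em nodal} if all its singularities are nodes.
Write $\mu(d)$ for the maximal number of singular points on a nodal surface of
degree $d$, and $s(d)$ for the maximal number on a surface of degree $d$ with
arbitrary isolated singularities. Clearly $\mu(d) \leq s(d)$. Catanese
\cite[Introduction]{c} asks whether the two numbers are always equal, and
records this for $d \leq 4$. {\em Our purpose is to answer this question
for $d \leq 7$, and to find the number $s(6)$.}

The values and bounds known so far are
$$\begin{array}{c|cccc}
d & 4 & 5 & 6 & 7 \\ \hline
\mu(d) & 16 & 31 & 65 & 99,\dots,104 \\
s(d) & 16 & 31 & 65,\dots,68 & 99,\dots,104
\end{array}$$
The value $\mu(5)=31$ is due to Beauville \cite{be}. Barth \cite{ba}
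constructed a sextic with 65 nodes, Jaffe and Ruberman \cite{jr} excluded 66
nodes, and Labs \cite{la} found a septic with 99 nodes. The upper bounds in
the last row are Varchenko's \cite{v}. In degree 5 his bound happens to be
sharp. For sextics with only rational double points Miyaoka's inequality
\cite{mi} gives the bound 66. The method of Jaffe and Ruberman uses even sets
of nodes and does not apply to other singularities; a cusp, for instance,
never belongs to an even set.

Our results are the following.

\medskip\noindent
{\bf Theorem~\ref{limit}.} {\em A surface of degree $d$, $4 \leq d \leq 7$,
with $n$ isolated singular points is a limit of nodal surfaces of degree $d$
with exactly $n$ nodes.}

\medskip\noindent
{\bf Theorem~\ref{sextic}.} {\em A sextic surface has at most $65$ isolated
singular points. If it has $65$, it is nodal.}

\medskip
In particular:
\begin{itemize}
\item $s(6)=65$;
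\item $s(7)=\mu(7)$, so every upper bound for the number of nodes on septics
holds for arbitrary isolated singularities too.
\end{itemize}
We do not determine $\mu(7)$, and for $d \geq 8$ Catanese's question stays
open.

The closest earlier result is that of Dimca \cite{d} and Kloosterman
\cite{kl}: the nodes of a nodal surface of degree $d \leq 7$ impose
independent conditions on forms of degree $d$. This fails for $d \geq 8$
\cite{kl}. With other singularities the conditions for an equisingular
deformation can be dependent already on sextics. (There are sextics with 36
cusps, and so with 72 conditions, although sextics have only 68 moduli.)
Thus one cannot deform the singularities independently. We show that
{\em one} condition more than passing through the singular points is still
independent, and that this is enough.

The use of Hodge ideals for independence statements is due to
Musta\c{t}\u{a} and Popa \cite{mp1}. We obtain the additional condition by
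applying their theorems on a covering of $\PP_3$, branched along a plane
adapted to the singularity. The dimension count in section~\ref{defo} follows
the classical argument of Severi and Zariski for plane curves.

\medskip
{\em Conventions:} We work over $\C$. Surfaces are reduced. They may be
reducible or singular along curves, unless they are called normal. The
{\em kernel} of a singular point is the kernel of the Hessian matrix of a
local equation, and the {\em corank} is the dimension of the kernel.

\section{Adjoint surfaces} \label{adjoint}

In this section we construct surfaces of degree $d$ which pass through all
singular points of $Y$ but one, and have a prescribed jet at the remaining
point.

Let $Z$ be a reduced divisor on a smooth variety and let $0<\alpha \leq 1$ be
rational. We write $I_1(\alpha Z)$ for the first Hodge ideal of $\alpha Z$
\cite{mp1}, or $I_1(\alpha F)$ if $Z$ has the equation $F=0$. This ideal sheaf
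is compatible with \'etale pull-back, and it is trivial away from the singular
locus of $Z$. We need three more of its properties.

\begin{itemize}
\item[(H1)] {\em Vanishing} \cite{mp1}. If $Z \subset \PP_3$ has degree $e$
and $\alpha e$ is an integer, then
$$H^1\bigl(\PP_3,\, I_1(\alpha Z) \otimes \OO(e+\alpha e-4)\bigr)=0.$$

\item[(H2)] {\em Restriction} \cite{mp1}. If $H$ is a smooth hypersurface,
not contained in $Z$, such that $Z|H$ is reduced, then
$$I_1(\alpha Z|H) \subset I_1(\alpha Z) \cdot \OO_H.$$
Equality holds for the general member $H$ of a linear system without base
points.

\item[(H3)] {\em Weights.} Give the coordinates on $\C^3$ positive weights
$w_1,w_2,w_3$. Assume that all monomials of $F$ have weight $\geq 1$, and that
the part of weight 1 has an isolated singularity. Then at the origin
$I_1(\alpha F)$ is contained in the ideal generated by $F$, its partial
derivatives, and the monomials of weight
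$$\geq 1+\alpha-(w_1+w_2+w_3).$$
\end{itemize}

Property (H3) combines two facts. Modulo $F$, the ideal $I_1(\alpha F)$ equals
the step $\tilde V^{1+\alpha}$ of the microlocal $V$-filtration \cite{mp2}.
And for such an $F$, the filtration induced by $\tilde V$ on the Jacobian ring
is the filtration by weights, shifted by $w_1+w_2+w_3$ \cite{sa,jksy}.

We use (H1) in the following form.

\begin{lemm} \label{interpolate}
Let $Z \subset \PP_3$ and $\alpha$ be as in {\rm (H1)}, and let $A$ be a set
of isolated singular points of $Z$. For each form $H_0$ of degree
$e+\alpha e-4$ there is a form $H$ of the same degree such that
$H-H_0 \in I_1(\alpha Z)$ at the points of $A$, and $H \in I_1(\alpha Z)$ at
all other points.
\end{lemm}

Proof. Let $W$ be the scheme defined by $I_1(\alpha Z)$. It is supported in
the singular locus of $Z$, so $A \cap W$ is open and closed in $W$. Consider
the section of $\OO_W(e+\alpha e-4)$ which equals $H_0$ at $A$ and vanishes
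elsewhere. By (H1) it lifts to $\PP_3$. \qed

Next we remove the non-degeneracy assumption from (H3). Let $a,b,c \geq 2$ be
integers and give the variables $u,y,z$ the weights $1/a,1/b,1/c$. Let
$\ida \subset \C[u,y,z]$ be a proper monomial ideal containing
$u^{a-1},y^{b-1},z^{c-1}$ and all monomials of weight $\geq 1$. Put
$$\sigma:=\frac1a+\frac1b+\frac1c+
\max\{\mbox{weight of } M:\; M \mbox{ a monomial not in } \ida\}.$$

\begin{lemm} \label{local}
Let $F \in \C[u,y,z]$ be square-free. Assume that all its monomials have
weight $\geq 1$ and that its partial derivatives belong to $\ida$. If
$\sigma<1+\alpha$, then $I_1(\alpha F) \subset \ida$.
\end{lemm}

Proof. The polynomial
$$\Phi(u,y,z,t)=F_t(u,y,z):=F+t\,(u^a+y^b+z^c)$$
is square-free. For general $t$ the part of weight 1 of $F_t$ has an isolated
singularity. All generators listed in (H3) belong to $\ida$, and $\ida$ is
primary to the origin. Hence $I_1(\alpha F_t) \subset \ida$ for general $t$.

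Now take $G \in I_1(\alpha \Phi)$ and a monomial $M \notin \ida$ in $u,y,z$.
The coefficient of $M$ in $G$ is a polynomial in $t$. By the equality in (H2)
it vanishes for general $t$, so it vanishes identically. The inclusion in (H2)
for the hyperplane $t=0$ then gives $I_1(\alpha F) \subset \ida$. \qed

We shall meet five cases. Their values of $\sigma$ are read off from the
monomial of highest weight outside $\ida$.
$$\begin{array}{c|c|l|c|c}
\mbox{case} & (a,b,c) & \ida & \mbox{monomial} & \sigma \\ \hline
1 & (2,2,2) & (u,\,y,\,z) & 1 & 3/2 \\
2 & (3,2,3) & (u^2,\,uz,\,z^2,\,y) & u,\ z & 3/2 \\
3 & (10,2,2) & (u^3,\,y,\,z) & u^2 & 13/10 \\
4 & (10,2,3) & (u^3,\,y,\,z^2) & u^2z & 22/15 \\
5 & (10,2,4) & (u^8,\,u^3z,\,y,\,z^3) & u^7,\ u^2z^2 & 31/20
\end{array}$$
In the cases 1--4 the condition $\sigma<1+\alpha$ holds for all $\alpha>1/2$.

\begin{prop} \label{points}
Let $Y$ be a surface of degree $d$, $4 \leq d \leq 7$, and let $P$ be an
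isolated singular point of $Y$. Let $V_P$ be the space of forms of degree $d$
vanishing at all singular points of $Y$ other than $P$.

{\bf a)} Some form in $V_P$ does not vanish at $P$.

{\bf b)} Let $v,v'$ be independent vectors in the kernel of $P$. Then the
functionals $h(P)$, $\partial_vh(P)$, $\partial_{v'}h(P)$ are linearly
independent on $V_P$.
\end{prop}

Proof. Put $\alpha:=4/d$, so that $1/2<\alpha \leq 1$ and $d+\alpha d-4=d$. At
each singular point of $Y$, isolated or not, case 1 of lemma~\ref{local} shows
that $I_1(\alpha Y)$ is contained in the maximal ideal. So by
lemma~\ref{interpolate} the space $V_P$ maps onto $\OO_P/I_1(\alpha Y)_P$.
This proves a).

For b) choose affine coordinates $u,y,z$ at $P$ with $v=\partial_u$ and
$v'=\partial_z$. The quadratic part of the equation of $Y$ then is a multiple
of $y^2$, possibly zero. Case 2 applies and gives
$I_1(\alpha Y)_P \subset (u^2,uz,z^2,y)$. \qed

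For a cusp on a septic this argument yields no derivative. We therefore pass
to a covering.

\begin{prop} \label{jets}
In the situation of proposition~\ref{points} assume that $Y$ is normal.

{\bf a)} Let $v \neq 0$ be a vector in the kernel of $P$. Then the functionals
$h(P)$ and $\partial_vh(P)$ are linearly independent on $V_P$.

{\bf b)} Let $d \leq 6$ and let $P$ have type $A_k$, $k \geq 3$. Then there
are local coordinates $x,y,z$ at $P$, in which the affine equation of $Y$
reads
\begin{equation} \label{form}
f=x^2+y^2+(\mbox{terms of order} \geq 3, \mbox{ without } z^3 \mbox{ and } yz^2),
\end{equation}
and for which $V_P$ maps onto $\OO_P/(y,x^2,xz,z^3)$.
\end{prop}

Proof. In b) let $v$ span the kernel of $P$. In both cases let $L$ be the line
through $P$ in the direction $v$, and let $\Pi$ be a general plane containing
$L$. The curve $Y \cap \Pi$ is reduced. Away from $L$ this is Bertini's
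theorem. And if $L \subset Y$, then $Y$ is smooth at a general point of $L$,
with tangent plane different from $\Pi$.

Choose homogeneous coordinates such that $\Pi$ is the plane $x_0=0$, and such
that $x_1x_2x_3$ vanishes at no singular point of $Y$. Consider the covering
$$\pi:\PP_3 \to \PP_3, \qquad
(u_0:u_1:u_2:u_3) \mapsto (u_0^5:u_1^5:u_2^5:u_3^5).$$
The surface $Z:=\pi^*Y$ is reduced of degree $5d$. We put
$$\alpha:=\frac{18}{5d}, \qquad I:=I_1(\alpha Z), \qquad
m:=u_0^2\,(u_1u_2u_3)^4.$$
Then $1/2<\alpha<1$, and the degree in lemma~\ref{interpolate} is
$5d+14=5d+\deg(m)$.

We first study $I$ at a point $\tilde Q$ lying over a singular point $Q$ of
$Y$. We work in the affine chart $x_3=1$. Let $g$ be a germ of a function at
$Q$ with $m \cdot \pi^*g \in I$ at $\tilde Q$.

{\em Points off $\Pi$.} Here $\pi$ is \'etale and $m$ is a unit. By case 1 of
lemma~\ref{local} we have $g(Q)=0$.

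{\em Points on $\Pi$.} Take coordinates $x,y,z$ centered at $Q$, with $x$ a
multiple of $x_0$. Then $x=u^5$ with $u$ a multiple of $u_0/u_3$, and $u,y,z$
are \'etale coordinates at $\tilde Q$. Up to a unit $m$ equals $u^2$. If
$f(x,y,z)$ is the equation of $Y$, then $Z$ has the square-free equation
$$F=f(u^5,y,z), \qquad \mbox{with} \quad
F_u=5u^4f_x, \quad F_y=f_y, \quad F_z=f_z.$$
Case 3 applies. So $u^2g(u^5,y,z) \in (u^3,y,z)$, and again $g(Q)=0$.

{\em The point $P$ in} a). Choose $L$ as the $z$-axis. The quadratic part of
$f$ involves $x$ and $y$ only, so $f_y,f_z \in (x,y,z^2)$. Now case 4 applies.
It shows $u^2g(u^5,y,z) \in (u^3,y,z^2)$, hence
$$g \in \idb:=(x,y,z^2).$$

{\em The point $P$ in} b). The quadratic part of $f$ has rank 2, and it does
not vanish on the general plane $\Pi$. So we may assume that it is $x^2+y^2$.
The monomial $z^3$ does not occur, because $P$ is not a cusp. We remove $yz^2$
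by adding a multiple of $z^2$ to $y$. This gives (\ref{form}), with $x$ and
$z$ still affine-linear functions. Put
$$\idb:=(y,x^2,xz,z^3).$$
Then $f_y,f_z \in \idb$ and $f_x \in (x,y,z)$, so the derivatives of $F$ belong
to $\ida=(u^8,u^3z,y,z^3)$. Since $d \leq 6$, we have
$1+\alpha \geq 8/5>31/20$, and case 5 applies. The monomials
$u^2,u^2z,u^2z^2,u^7$ do not lie in $\ida$. Therefore $1,z,z^2,x$ do not occur
in $g$, that is, $g \in \idb$.

\medskip
Now we construct the forms. The set $A:=\pi^{-1}(P)$ consists of isolated
singular points of $Z$. Indeed, a singular point of $Z$ near $A$ lies over a
singular point of $Y$ or of the reduced curve $Y \cap \Pi$. Let $h_0$ be any
form of degree $d$. By lemma~\ref{interpolate} there is a form $H$ of degree
$5d+14$ with
\begin{equation} \label{cong}
H-m \cdot \pi^*h_0 \in I \quad \mbox{at } A, \qquad
H \in I \quad \mbox{away from } A.
\end{equation}
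The group $(\Z/5)^4$ acts by multiplying the $u_i$ with fifth roots of unity.
It preserves $Z$, $I$ and $A$, and it acts on $m \cdot \pi^*h_0$ by the
character of $m$. So (\ref{cong}) stays true if we replace $H$ by its component
belonging to this character. This component is $m \cdot \pi^*h$ for some form
$h$ of degree $d$. By the local results above, $h \in V_P$ and
$h-h_0 \in \idb$ at $P$.

In both cases $\OO_P/\idb$ is spanned by polynomials of degree $\leq 2$. As
$h_0$ was arbitrary, $V_P$ maps onto $\OO_P/\idb$. \qed

\section{Deformations} \label{defo}

Let $S_d$ be the vector space of forms of degree $d$ on $\PP_3$, and put
$N:=\dim S_d$. We compare the results of section~\ref{adjoint} with the
tangent spaces to families of singular surfaces.

\begin{lemm} \label{codim}
Let $4 \leq d \leq 7$ and let $T \subset S_d$ be an irreducible subvariety.
Assume that the general $g \in T$ defines a reduced surface $Y_g$ with at
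least $n$ isolated singular points. Then $T$ has codimension

{\bf a)} $\geq n+1$, unless $Y_g$ is nodal with exactly $n$ nodes;

{\bf b)} $\geq n+d+1$, if $Y_g$ is singular along a curve;

{\bf c)} $\geq n+2$, if $d \leq 6$ and $Y_g$ is normal with a singular point
which is neither a node nor a cusp.
\end{lemm}

Proof. Consider the variety of pairs $(g,P)$, where $g \in T$ and $P$ is a
singular point of $Y_g$. Decompose it into finitely many smooth strata. Do
this in such a way that the constructible set of pairs, for which $P$ has
corank 1 and is not a cusp, is a union of strata. Let $g$ be a general point of
$T$. By generic smoothness each stratum maps submersively to $T$ at all its
points over $g$.

Let $h \in S_d$ be tangent to $T$ at $g$, and let $P$ be a singular point of
$Y_g$. Then there is an arc $(g_t,P_t)$ in the stratum of $(g,P)$ with
$$g_t=g+th+\dots, \qquad P_t=P+t\xi+\dots.$$
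Differentiating $g_t(P_t)=0$ and $dg_t(P_t)=0$ gives $h(P)=0$ and
$dh(P)+\mathrm{Hess}_P(g)\,\xi=0$. Since the Hessian is symmetric, we get
\begin{equation} \label{tangent}
h(P)=0, \qquad \partial_vh(P)=0 \quad \mbox{for all $v$ in the kernel of } P.
\end{equation}

Fix $n$ isolated singular points of $Y_g$. By proposition~\ref{points}~a),
vanishing at these points imposes $n$ independent conditions on the forms
which vanish at all remaining singular points. One more singular point
therefore gives codimension $\geq n+1$. A singular curve gives codimension
$\geq n+d+1$, because any $d+1$ points impose independent conditions on
$S_d$. This proves b).

For a) we may now assume that $Y_g$ has exactly $n$ singular points. If one of
them is not a node, then by proposition~\ref{jets}~a) there are $n+1$
independent conditions among (\ref{tangent}).

For c) let $P$ be the singular point in question. The other singular points
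impose at least $n-1$ independent conditions. So it suffices to find three
conditions at $P$ which hold for all tangent vectors $h$ and are independent
on $V_P$. If $P$ has corank $\geq 2$, they are provided by (\ref{tangent}) and
proposition~\ref{points}~b).

Otherwise $P$ has type $A_k$, $k \geq 3$, and we use the coordinates of
proposition~\ref{jets}~b). For small $t$ the equations
$\partial_xg_t=\partial_yg_t=0$ define a smooth curve through $P_t$. Let
$\gamma_t(\zeta)$ be its parametrization by $\zeta=z-z(P_t)$. As $P_t$ has
corank 1 and is not a cusp,
$$g_t(\gamma_t(\zeta))=O(\zeta^4).$$
In particular $dg(\gamma_0(\zeta))=O(\zeta^3)$. Differentiating with respect
to $t$ we find
\begin{equation} \label{third}
h(\gamma_0(\zeta))=O(\zeta^3).
\end{equation}
By (\ref{form}) we have $x=O(\zeta^2)$ and $y=O(\zeta^3)$ along $\gamma_0$. So
restriction to $\gamma_0$ maps $\OO_P/(y,x^2,xz,z^3)$ onto
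$\C[\zeta]/(\zeta^3)$. By proposition~\ref{jets}~b) the three conditions
(\ref{third}) are independent on $V_P$. \qed

\begin{theo} \label{limit}
Let $P_1,\dots,P_n$ be distinct isolated singular points on a surface $Y$ of
degree $d$, $4 \leq d \leq 7$. Then there is a one-parameter family of
surfaces $Y_t$ of degree $d$, with $Y_0=Y$, such that for $t \neq 0$ the
surface $Y_t$ is nodal with exactly $n$ nodes, and these nodes tend to
$P_1,\dots,P_n$. In particular $s(d)=\mu(d)$.
\end{theo}

Proof. Let $f$ be an equation of $Y$. Consider the set of all
$$(g,Q_1,\dots,Q_n) \in S_d \times (\PP_3)^n$$
with $g(Q_i)=0$ and $dg(Q_i)=0$ for all $i$. Locally it is defined by $4n$
equations. So an irreducible component $X$ through $(f,P_1,\dots,P_n)$ has
dimension $\geq N-n$.

At the general point of $X$ the form $g$ is square-free, and the $Q_i$ are
distinct isolated singular points of $Y_g$, since these conditions are open.
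So $X$ is generically finite over the closure $T \subset S_d$ of its image,
and $T$ has codimension $\leq n$. By lemma~\ref{codim}~a) the general surface
$Y_g$ is nodal with exactly $n$ nodes. An arc in $X$ which starts at
$(f,P_1,\dots,P_n)$ and runs through such general points gives the family.
\qed

\medskip
For sextics we can also describe the extremal case. Let $\tilde Y$ be the
minimal resolution of a nodal surface, with exceptional curves $E_i$. A set of
nodes is {\em even} if the sum of the corresponding classes $E_i$ is divisible
by 2 in $H^2(\tilde Y,\Z)$. The even sets form a binary code. Kurz proved, with
the help of a computer, that each nodal sextic with 65 nodes has the same code
as Barth's sextic \cite[Appendix C]{c}, \cite{ku}. This code is generated by
the spheres of radius 3 in a graph on the 65 nodes, in which each vertex has 24
vertices at distance 3 \cite[Introduction]{c}. We only need the following
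consequence, and only for the very last step:

\begin{itemize}
\item[(K)] On a nodal sextic with 65 nodes each node belongs to an even set.
\end{itemize}

\begin{theo} \label{sextic}
A sextic surface $Y \subset \PP_3$ has at most $65$ isolated singular points.
If it has $65$, then they are nodes, and $Y$ has no other singularities.
\end{theo}

Proof. The bound follows from theorem~\ref{limit} and $\mu(6)=65$ \cite{jr}.
Now let $Y:\,f=0$ have isolated singular points $P_1,\dots,P_{65}$. We exclude
three possibilities, one after the other.

\medskip
{\em Case 1: $Y$ is singular along a curve.} Choose a point $P_0$ on this
curve. Form the variety $X$ as in the last proof, now for the 66 points
$P_0,\dots,P_{65}$. It has dimension $\geq N-66$. At its general point
$Q_1,\dots,Q_{65}$ are isolated singular points, and $Q_0$ is different from
them. By the bound just proved, $Q_0$ lies on a singular curve of $Y_g$. The
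general fibre of $X \to T$ has dimension $\leq 1$, so $T$ has codimension
$\leq 67$. But by lemma~\ref{codim}~b) the codimension is at least 72. Hence
$Y$ is normal.

\medskip
{\em Case 2: $P_1$ is neither a node nor a cusp.} Then the germ $(Y,P_1)$ has
small deformations with two singular points on the same fibre. This is clear
for $A_k$, $k \geq 3$. A singularity of corank $\geq 2$ deforms to $D_4$, and
hence to $A_3$. On the other hand, a node or a cusp has no such deformation,
because a polynomial of degree $\leq 3$ in one variable has at most one
multiple root.

Fix an affine chart $\C^3$ containing all the $P_i$, and identify $S_e$ with
the space of polynomials of degree $\leq e$ on it. Take $e \geq 6$ so large
that $S_e$ is a versal deformation of $(Y,P_1)$. Let
$$W \subset S_e \times \C^3 \times \C^3$$
be the closure of the set of triples $(g,Q_0,Q_1)$ such that $Q_0 \neq Q_1$ are
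singular points of $g=0$. This set is a vector bundle over the pairs of
distinct points, so $W$ is irreducible of dimension $\dim S_e-2$. It contains
$(f,P_1,P_1)$.

On $W \times (\C^3)^{64}$ we impose the linear equations $g \in S_6$, and the
$4 \cdot 64$ equations which make $Q_2,\dots,Q_{65}$ singular points of $g=0$.
Let $X$ be a component of the resulting variety through
$(f,P_1,P_1,P_2,\dots,P_{65})$. Then
$$\dim X \geq N-2-64=N-66.$$
At the general point of $X$ the sextic $Y_g$ is normal. So the closure
$T \subset S_6$ of the image of $X$ has codimension $\leq 66$. Moreover the
points $Q_0,\dots,Q_{65}$ are distinct, except that perhaps $Q_0=Q_1$. Since 66
singular points are impossible, we do have $Q_0=Q_1$. But
$(g,Q_1,Q_1) \in W$, so $Q_1$ is neither a node nor a cusp. Now
lemma~\ref{codim}~c) shows that $T$ has codimension $\geq 67$, a
contradiction.

\medskip
{\em Case 3: all $P_i$ are nodes or cusps, and $P_1$ is a cusp.} Take the
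family $Y_t$ of theorem~\ref{limit}. After a base change it has a simultaneous
minimal resolution $\tilde Y_t$ \cite{br}, and we identify the lattices
$H^2(\tilde Y_t,\Z)$. Let $R_i$ be the sublattice spanned by the exceptional
curves over $P_i$. These sublattices are mutually orthogonal.

For small $t \neq 0$ let $E_i \subset \tilde Y_t$ be the curve over the node
near $P_i$. It lies in a neighbourhood of the exceptional set over $P_i$ which
retracts onto this set. So its class is a vector of square $-2$ in $R_i$. The
lattice $R_1$ has type $A_2$, hence it contains a class $r$ with $r.E_1=1$. By
(K) there is an even set $J$ of nodes of $Y_t$ with $1 \in J$. But then
$$r.\sum_{i \in J}E_i=r.E_1=1,$$
although the sum is divisible by 2. This excludes the last case. \qed

\end{document}
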